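\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\k}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\D}{\mathsf{D}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\title{Hydrodynamic limit and cutoff for a polymer\\ on a sticky wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

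\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the corner-flip dynamics of a non-negative lattice path of length $N$,
which gains a factor $\la$ for each contact with a wall and may be pulled away
from it by a weak force. For every $\la>2$ we show that, under diffusive
scaling, a droplet converges to the unique solution of a free boundary problem
with contact slope $1-2/\la$. Without the force this was conjectured by Lacoin,
who treated $\la=\infty$. In the absence of the force we also prove, for every
$\la>2$, that the dynamics has cutoff at an explicit multiple of $N^2$, that its
spectral gap is of order $1/N$, and that local correlations decay at least as
fast as $\exp(-c\sqrt t)$.
\end{abstract}

\section{Introduction}

A basic model of wetting is a nearest-neighbor path
$\eta=(\eta_x)_{0\le x\le N}$ with $\eta_0=\eta_N=0$, constrained to be
non-negative and weighted by a factor $\la>0$ for each of its zeros. Its statics
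are well understood, see Fisher \cite{Fi} and Giacomin \cite{Gi}. The path is
repelled from the wall if $\la<2$, and is localized on it if $\la>2$. In the
localized phase, a path whose end is lifted to a macroscopic height leaves the
wall with the slope
\begin{equation}\label{eq:alpha}
\a=1-\frac2\la,
\end{equation}
see Lacoin and Teixeira \cite{LT}.

The associated heat-bath dynamics was studied by Caputo, Martinelli and
Toninelli \cite{CMT}. For $\la>2$ they placed the spectral gap between $c/N^2$
and $C/N$, and the mixing time between $cN^2$ and $CN^2\log N$. They also showed
that local correlations in infinite volume decay like a stretched exponential,
with an exponent between $1/3$ and $1/2$. Lacoin \cite{L} obtained the diffusive
scaling limit in two cases. It is the heat equation if $\la\le1$, and a Stefan
problem with contracting boundaries if $\la=\infty$, in which case a contact is
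never lost. He conjectured that for $2<\la<\infty$ the limit is a free boundary
problem with the contact slope \eqref{eq:alpha}. Yang \cite{Y} proved cutoff on
the scale $N^2\log N$ for $\la\le1$ and, from the extremal paths, for $1<\la<2$.
Lacoin and Yang \cite{LY} added a pulling force of order $1/N$ and determined
when the dynamics becomes metastable. To our knowledge, for $2<\la<\infty$ the
scaling limit has remained open and the bounds of \cite{CMT} have not been
improved.

In this paper we prove Lacoin's conjecture, allowing also a pulling force. We
then settle the three questions left by the bounds of \cite{CMT}. The mixing time
is asymptotic to $T_\la N^2$ with an explicit constant, the gap is of order
$1/N$, and the exponent is $1/2$.

We follow the method of Funaki and Sasada \cite{FS} for evolving Young diagrams.
They regard the steps of the interface as a weakly asymmetric exclusion process
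attached to a reservoir, and linearize it in the bulk by G\"artner's microscopic
Hopf--Cole transformation \cite{G}. The boundary condition then comes from a
balance: a particle number of order $N$ cannot absorb a net flux for a time of
order $N^2$, so creation and annihilation at the reservoir must cancel. No
one-block or two-block estimate is needed. For the polymer, the reservoir is the
pinned part of the path. It moves, and the objects it exchanges with the droplet
are short excursions. We balance these exchanges with the relative entropy in
the role of the particle number. An exact coupling of uniformly distributed
paths expresses the balance directly in terms of the macroscopic slope, so that
block estimates are again avoided.

Section 2 defines the model and states the results, Theorems \ref{thm:hydro},
\ref{thm:cutoff} and \ref{thm:gap}. Section 3 establishes the balance at a
contact point, Lemma \ref{lem:balance}, and derives from it both the slope
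\eqref{eq:alpha} and a bound on long excursions. The hydrodynamic limit,
including the uniqueness for the free boundary problem, is proved in Section 4.
Section 5 treats the relaxation to equilibrium.

The coupling in Section 3 is a version for forests of a construction of Luczak
and Winkler \cite{LW}. Such couplings were used to bound spectral gaps of chains
on Dyck paths and trees in \cite{BCMNS} and \cite{CaS}. The control of Dirichlet
forms by entropy is due to Guo, Papanicolaou and Varadhan \cite{GPV}. Exclusion
processes with moving boundaries were studied by Chayes and Swindle \cite{CS},
and our limit equation without force is the flame propagation problem of
Caffarelli and V\'azquez \cite{CV} on an interval. The scales $N^2$, $1/N$ and
$\sqrt t$ are also those predicted for the planar Ising model in a pure phase
\cite{HF}, \cite{BM}; see \cite{GG} for a recent polynomial bound in that model.

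\section{The polymer dynamics and main results}

For even $N\ge2$, let
$$
\Om_N=\{\eta\in\Z^{\{0,\dots,N\}};\ \eta\ge0,\ \eta_0=\eta_N=0,\
|\eta_{x+1}-\eta_x|=1\}.
$$
An \emph{excursion} is the part of a path between two consecutive zeros. For
$\la>0$ and $\si\ge0$, the probability measure $\pi_\si$ on $\Om_N$ is given by
$$
\pi_\si(\eta)\propto\la^{\sharp\{1\le x\le N;\ \eta_x=0\}}
\exp\Big(\frac\si N\sum_x\eta_x\Big),
$$
and we write $\pi=\pi_0$. For $0<z<N$, let $\eta^z$ be obtained from $\eta$ by
replacing $\eta_z$ with $\eta_{z-1}+\eta_{z+1}-\eta_z$ if this number is
non-negative, and let $\eta^z=\eta$ otherwise. The generator and its Dirichlet
form are
\begin{gather*}
\cL_\si g(\eta)=\sum_zc_\si(\eta,z)\{g(\eta^z)-g(\eta)\},\qquad
c_\si(\eta,z)=\frac{2\pi_\si(\eta^z)}{\pi_\si(\eta)+\pi_\si(\eta^z)},\\
\cE_\si(g)=\frac12\sum_{\eta,z}\pi_\si(\eta)c_\si(\eta,z)\{g(\eta^z)-g(\eta)\}^2.
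\end{gather*}
The index $\si$ is dropped when $\si=0$. Thus each height is resampled at rate
$2$; the clock in \cite{CMT} and \cite{Y} is slower by a factor $2$. The letters
$c,C$ denote positive constants which do not depend on $N$. Note that
$c\le c_\si(\eta,z)\le2$ and
\begin{equation}\label{eq:pimin}
\min_\eta\pi_\si(\eta)\ge e^{-CN}.
\end{equation}
Common clocks and common uniform variables for the resampling define the usual
\emph{monotone coupling}. Under it the path is non-decreasing in its initial
state and in $\si$, and non-increasing in $\la$.

\subsection{Hydrodynamic limit}

Let $X$ be the set of non-negative $1$-Lipschitz functions on $[0,1]$ vanishing
at $0$ and $1$. It is compact for the uniform norm. For $\psi\in X$ with
$\psi\not\equiv0$, set $l(\psi)=\inf\{\psi>0\}$ and $r(\psi)=\sup\{\psi>0\}$. To
$\eta\in\Om_N$ we assign $\psi^N_\eta\in X$, the linear interpolation of
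$\psi^N_\eta(x/N)=\eta_x/N$. We write $\psi^N(t,u)=\psi^N_{\eta(t)}(u)$, where
$\eta(t)$ is the process generated by $N^2\cL_\si$.

Let $\la>2$. A continuous function $\psi(t,u)$ with $\psi(t,\cdot)\in X$ is
called a \emph{solution of the free boundary problem} if it has the following
three properties.
\begin{itemize}
\item[(a)] On the open set $\{t>0,\ \psi>0\}$, it is smooth and satisfies
\begin{equation}\label{eq:pde}
\partial_t\psi=\partial_u^2\psi+\si\{1-(\partial_u\psi)^2\}.
\end{equation}
\item[(b)] The weak derivative $\partial_t\psi$ is square integrable on
$(0,T)\times(0,1)$ for every $T$.
\item[(c)] For almost every $t$ with $\psi(t,\cdot)\not\equiv0$, the one-sided
derivatives at $l=l(\psi(t,\cdot))$ and $r=r(\psi(t,\cdot))$ exist, and
\begin{align*}
\partial_u\psi(t,l+)&\ge\a,\quad\text{with equality if }l>0,\\
-\partial_u\psi(t,r-)&\ge\a,\quad\text{with equality if }r<1.
\end{align*}
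\end{itemize}
Solutions on a bounded time interval are defined in the same way.

\begin{thm}\label{thm:hydro}
Let $\la>2$ and $\si\ge0$, and let $\psi_0\in X$ be such that $\{\psi_0>0\}$ is
an interval, possibly empty. Then the free boundary problem has a unique
solution $\psi$ with $\psi(0,\cdot)=\psi_0$. If $\psi^N(0,\cdot)\to\psi_0$ in
probability, then
\begin{equation}\label{eq:conv}
\lim_{N\to\infty}\mathbb P\Big[\sup_{t\le T,\,u\in[0,1]}
|\psi^N(t,u)-\psi(t,u)|>\de\Big]=0
\end{equation}
for all $T,\de>0$.
\end{thm}

Letting $\la\downarrow2$ gives the limit for the remaining values of $\la$,
including the critical one.

\begin{cor}\label{cor:sub}
Let $0<\la\le2$, $\si\ge0$ and $\psi_0\in X$, with $\psi_0\not\equiv0$ if
$\si>0$. If $\psi^N(0,\cdot)\to\psi_0$ in probability, then \eqref{eq:conv}
holds, where $\psi$ solves \eqref{eq:pde} on the whole interval $(0,1)$ with
zero boundary values and initial value $\psi_0$.
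\end{cor}

\begin{rem}
If $\si=0$ and the solution is smooth up to a free boundary $l(t)>0$,
differentiating $\psi(t,l(t))=0$ gives
$l'(t)=-\partial_u^2\psi(t,l(t)+)/\a$. For $\a=1$ this is the Stefan condition
of \cite{L}. Every classical solution with property {\rm(b)} coincides with
ours. We do not study the regularity of the free boundary, nor initial profiles
consisting of several droplets when $\la>2$.
\end{rem}

\subsection{Relaxation to equilibrium}

Let $\si=0$. We denote by $\gap_N$ the spectral gap of $\cL$, and by
$$
T_N(\de)=\inf\Big\{t;\ \max_\eta\|e^{t\cL}(\eta,\cdot)-\pi\|_{TV}\le\de\Big\}
$$
its mixing time. Set
$$
a(t)=\frac8{\pi^3}\sum_{j=0}^\infty\frac{(-1)^j}{(2j+1)^3}e^{-\pi^2(2j+1)^2t},
\qquad T_\la=\min_{t\ge0}\Big\{t+\frac{a(t)}{2\a}\Big\},
$$
where $\pi$ is the usual numerical constant.

\begin{thm}\label{thm:cutoff}
For every $\la>2$ and $0<\de<1$, we have $\lim_{N\to\infty}T_N(\de)/N^2=T_\la$.
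\end{thm}

\begin{thm}\label{thm:gap}
For every $\la>2$ there are $c,C>0$ such that, for all even $N\ge4$,
$$
\frac cN\le\gap_N\le\frac CN.
$$
Moreover, if $F$ depends only on the heights at $q$ sites, then for all $t\ge0$
\begin{equation}\label{eq:decay}
\Var_\pi(e^{t\cL}F)\le Cq\|F\|_\infty^2e^{-c\sqrt t}.
\end{equation}
\end{thm}

\begin{rem}
The upper bound on the gap is contained in \cite{CMT}. The only result on this
dynamics which we take from the literature is the following theorem of
\cite{CMT}: for every $\la>0$ there is $c>0$ such that
\begin{equation}\label{eq:CMT}
\gap_n\ge c/n^2\quad\text{for all even }n\ge4.
\end{equation}
It is used in Section 5, on intervals of length $O((\log N)^2)$.
\end{rem}

\section{Balance at a contact point}

The estimates of this section are static. We fix $\la>2$ and a real function $g$
on $\Om_N$, and denote by $\mu$ the measure $g^2\pi$. Paths are written as words
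in the letters $\U$ and $\D$, for up and down steps. The word $\U\D$ is called a
\emph{peak}.

\subsection{Insertion of a peak}

For $h\ge1$ and $m\ge0$, let $S(h,m)$ be the set of paths from height $0$ to
height $h$ which have $m$ down steps and are strictly positive after the
starting point. By the ballot theorem, its cardinality is
$b_h(m)=\frac h{2m+h}\binom{2m+h}m$. Hence
\begin{equation}\label{eq:rho}
\rho_h(m):=\frac{b_h(m+1)}{b_h(m)}=\frac{(2m+h)(2m+h+1)}{(m+1)(m+h+1)}.
\end{equation}
This ratio increases with $h$. Also $\rho_1(m)=2(2m+1)/(m+2)$ increases with $m$
and lies in $[1,4)$. There are $b_1(k-1)$ excursions of length $2k$, and
\begin{equation}\label{eq:catalan}
\sum_{k\ge1}b_1(k-1)z^k=\frac{1-\sqrt{1-4z}}2,\qquad|z|\le\frac14.
\end{equation}
For $h=1$ the next lemma is the theorem of Luczak and Winkler \cite{LW} on
binary trees, and the proof follows their recursive scheme.

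\begin{lem}\label{lem:peak}
The uniform distributions on $S(h,m)$ and $S(h,m+1)$ can be coupled so that the
second word is obtained from the first by inserting a peak.
\end{lem}

\begin{proof}
We use induction on the length $2m+h$. The claim is clear for $S(1,0)=\{\U\}$
and $S(1,1)=\{\U\U\D\}$. If $h=1$ and $m\ge1$, deleting the last letter reduces
it to the claim for $(2,m-1)$.

Let $h\ge2$. Cutting a uniform path in $S(h,m)$ at its last visit to height $1$
gives a path in $S(1,I_m)$ followed by a path in $S(h-1,J_m)$, where
$I_m+J_m=m$. Given $I_m$, the two pieces are independent and uniform. It is
enough to show that $I_{m+1}$ stochastically dominates $I_m$ and that $J_{m+1}$
stochastically dominates $J_m$. Indeed, the quantile coupling then satisfies
$I_{m+1}-I_m\in\{0,1\}$. We keep one piece unchanged and apply the induction
hypothesis to the other.

For $0\le j\le m$,
$$
\frac{P(J_{m+1}=j)}{P(J_m=j)}=\frac{\rho_1(m-j)}{\rho_h(m)}\le1,
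$$
which gives the domination for $J$. For $0\le i\le m$, the corresponding ratio
for $I$ is $\rho_{h-1}(m-i)/\rho_h(m)$. It exceeds $1$ if and only if
$R(m-i)>0$, where
$$
R(j)=(2j+h-1)(2j+h)-\rho_h(m)(j+1)(j+h).
$$
We have $R(m)\le0$ and $R(-1)=(h-2)(h-3)\ge0$. The polynomial $R$ is convex or
concave. In either case, $R(j)>0$ with $0\le j\le m$ implies $R>0$ on $[0,j]$.
Therefore $P(I_{m+1}=i)-P(I_m=i)$ is non-positive on an initial segment of
$\{0,\dots,m+1\}$ and positive on the rest. This gives the domination for $I$.
\end{proof}

\subsection{Exchange of an excursion with the pinned region}

A \emph{frame} $o$ consists of sites $x<y$ and of the restriction of a path in
$\Om_N$ to $[0,x]\cup[y,N]$, where $\eta_x=0$ and $\eta_y=h\ge1$. We write
$y-x=2m+h$. Among the paths which agree with $o$, let $A(o)$ be the set of those
with no zero in $(x,y]$, and let $A_k(o)$ be the set of those having exactly one
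zero in $(x,y]$, located at $x+2k$. Then
\begin{equation}\label{eq:w}
w_k(o):=\frac{\pi(A_k(o))}{\pi(A(o))}=\la b_1(k-1)\frac{b_h(m-k)}{b_h(m)},
\end{equation}
which is understood to be $0$ if $m<k$. Let $\cE_{o,k}$ be the part of the sum
defining $\cE(g)$ which comes from the pairs $(\eta,z)$ such that $x<z<y$, the
path $\eta$ agrees with $o$, and its last zero before $y$ lies in $[x,x+2k]$.

\begin{lem}\label{lem:balance}
For every $k\ge1$ there is a constant $C_k$ such that, for every frame $o$,
$$
\Big(\sqrt{w_k(o)\mu(A(o))}-\sqrt{\mu(A_k(o))}\Big)^2\le C_k(y-x)\cE_{o,k}.
$$
\end{lem}

\begin{proof}
We may assume $m\ge k$. We identify a path agreeing with $o$ with its word on
$[x,y]$. By Lemma \ref{lem:peak}, there are uniformly distributed words
$\zeta_j\in S(h,m-j)$, $0\le j\le k$, such that $\zeta_j$ is obtained from
$\zeta_{j-1}$ by deleting a peak. Let $e$ be an independent uniform excursion of
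length $2k$. Then $\zeta_0$ is uniform in $A(o)$, and the concatenation
$e\zeta_k$ is uniform in $A_k(o)$.

We join these two paths by corner flips in $k+1$ stages. In stage $j\le k$ we go
from $(\U\D)^{j-1}\zeta_{j-1}$ to $(\U\D)^j\zeta_j$ by moving the extra peak to
the left, one letter at a time. Each move is of the form $\U\U\D\to\U\D\U$ or
$\D\U\D\to\U\D\D$, so it is a single flip. In the last stage we raise $(\U\D)^k$
to $e$ by at most $k^2$ upward flips. There are at most $2k(y-x)$ flips in all.
Each of them is one of the pairs $(\eta,z)$ entering $\cE_{o,k}$. Since $\la>1$,
each intermediate path has $\pi(\eta)\ge p$, where $p$ is the common probability
of the paths in $A(o)$.

Suppose that a given pair $(\eta,z)$ is used in stage $j\le k$. The site $z$ and
the direction of the flip determine the position of the moving peak, and
deleting that peak recovers $\zeta_j$. In the last stage $\eta$ determines
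$\zeta_k$. A pair is used at most once in each stage, and
$b_h(m-j)\ge b_h(m-k)$. Hence the expected number of uses of $(\eta,z)$ is at
most $(k+1)/b_h(m-k)$. Since $\pi(A_k(o))=\la p\,b_1(k-1)b_h(m-k)$, the Schwarz
inequality gives
$$
\pi(A_k(o))\,E\big[\{g(\zeta_0)-g(e\zeta_k)\}^2\big]\le C_k(y-x)\cE_{o,k}.
$$
Finally,
$$
\pi(A_k(o))E[g(\zeta_0)^2]=w_k(o)\mu(A(o)),\qquad
\pi(A_k(o))E[g(e\zeta_k)^2]=\mu(A_k(o)),
$$
and the lemma follows from the triangle inequality in $L^2$.
\end{proof}

\subsection{Long excursions}

The first consequence of the balance is an inequality of Hardy type. Its
constant is linear in the length of the excursions.

\begin{lem}\label{lem:hardy}
For $0\le j\le N$, let $B_j$ be an event depending only on $(\eta_z)_{z\ge j}$.
Then, for $1\le n_0\le n_1$,
\begin{multline*}
\sum_j\mu\big(B_j\cap\{\text{an excursion with length in $[n_0,n_1]$ ends at $j$}\}\big)\\
\le Cn_1\cE(g)+Ce^{-cn_0}\sum_j\mu(B_j),
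\end{multline*}
where $c$ and $C$ depend only on $\la$.
\end{lem}

\begin{proof}
Since $\la>2$, by \eqref{eq:catalan} we can fix $K$ and $\k>0$ with
$\la\sum_{k\le K}b_1(k-1)4^{-k}\ge(1+\k)^3$. We may assume $n_0>2K$. Let $p(n)$
be the sum over $j$ of the $\mu$-measure of the event that $B_j$ occurs and an
excursion of length $2n$ ends at $j$. Define $p_k(n)$ by requiring in addition
that the preceding excursion exists and has length $2k$. Then
$\sum_kp_k(n)\le p(n)$.

For $n>K$ and $k\le K$, apply Lemma \ref{lem:balance} to all frames with
$x=j-2n$, $y=j-1$ and $\eta_j=0$ on which $B_j$ occurs. Here $h=1$, so
$w_k(o)\ge\la b_1(k-1)4^{-k}$. We use $s^2\le(1+\k)t^2+(1+1/\k)(s-t)^2$ and sum
over $j$, the frames and $k$. This gives
\begin{equation}\label{eq:rec}
(1+\k)^2p(n)\le\sum_{k\le K}p_k(n-k)+Cn\,\cE^{(n)},
\end{equation}
where $\cE^{(n)}$ is the sum of the terms $\cE_{o,k}$ involved.

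If a pair $(\eta,z)$ enters one of these terms, then the excursion of $\eta$
ending at $j$ meets $[z,z+2K]$, and $x$ is within distance $2K$ of its left end.
So the pair determines the frame up to a bounded number of choices, and
$\sum_n\cE^{(n)}\le C\cE(g)$.

The weight $\fa(n)=\min\{1,(1+\k)^{(n-n_0/2)/K}\}$ satisfies
$\fa(n+k)\le(1+\k)\fa(n)$ for $k\le K$. Put
$\Sigma=\sum_{K<n\le n_1/2}\fa(n)p(n)$. Multiplying \eqref{eq:rec} by $\fa(n)$
and summing, we get
$$
(1+\k)^2\Sigma\le(1+\k)\Big\{\Sigma+\fa(K)\sum_j\mu(B_j)\Big\}+Cn_1\cE(g).
$$
Since $\fa(K)\le Ce^{-cn_0}$ and $\fa(n)=1$ for $n\ge n_0/2$, the proof is
complete.
\end{proof}

In particular, if $\mu$ is a probability measure, taking $B_j=\Om_N$ gives
\begin{equation}\label{eq:hardy}
\mu(\text{some excursion has length in }[n_0,n_1])\le Cn_1\cE(g)+CNe^{-cn_0}.
\end{equation}
We set $n_N=\lceil(\log N)^2\rceil$ and denote by $\cB_N$ the event that some
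excursion is longer than $2n_N$.

\subsection{The contact slope}

The following proposition takes the place of the ergodic property at the
reservoir in \cite{FS}.

\begin{prop}\label{prop:slope}
Let $\mu_N=g_N^2\pi$ be probability measures on $\Om_N$ such that
$\sup_NN\cE(g_N)<\infty$.

{\rm(1)} Let $Q$ be a limit point of the laws of $\psi^N_\eta$ under $\mu_N$.
For $Q$-almost every $\psi\not\equiv0$, with $l=l(\psi)$,
\begin{equation}\label{eq:slope}
\limsup_{u\downarrow l}\frac{\psi(u)}{u-l}\ge\a,\qquad\text{and}\qquad
\liminf_{u\downarrow l}\frac{\psi(u)}{u-l}\le\a\quad\text{if }l>0.
\end{equation}
The reflected statement holds at $r(\psi)$.

{\rm(2)} If $\psi^N_\eta\to0$ in probability under $\mu_N$, then
$\mu_N(\cB_N)\to0$.
\end{prop}

\begin{proof}
{\it Step 1}. Call an excursion \emph{long} if its length exceeds $\sqrt N$. Let
$L$ be the left end of the first long excursion, with $L=N$ if there is none.
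Let $J$ be the length of the excursion ending at $L$, with $J=0$ if $L=0$. By
\eqref{eq:hardy},
\begin{equation}\label{eq:meso}
\limsup_{N\to\infty}\mu_N(\text{some excursion has length in }[n_N,\de N])
\le C\de.
\end{equation}
Next apply Lemma \ref{lem:hardy} with $n_0=2K$ and $n_1=\sqrt N$, where $B_j$ is
the event that an excursion longer than $\de N$ starts at $j$. Since
$\sum_j\mu_N(B_j)\le1/\de$ and $J\le\sqrt N$, together with \eqref{eq:meso} this
gives
$$
\limsup_{N\to\infty}\mu_N(L<N,\ J>2K)\le C\de+Ce^{-cK}/\de.
$$
Therefore
\begin{equation}\label{eq:J}
\lim_{K\to\infty}\limsup_{N\to\infty}\mu_N(L<N,\ J>2K)=0.
\end{equation}

\noindent{\it Step 2}. Let $0<\e<1$ and $n=\lfloor\e N\rfloor$. Fix a continuous
function $\fa:\R\to[0,1]$ which equals $1$ on $[1,2]$ and vanishes outside
$(1/2,3)$. For a continuous function $f:[0,1]^2\to\R$, consider the random
variable
$$
\Phi(f)=\sum_{y\in n\Z\cap(L,N)}1_{\{\eta>0\text{ on }(L,y]\}}\,
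\fa\Big(\frac{y-L}n\Big)f\Big(\frac LN,\frac{\eta_y}{y-L}\Big).
$$
It satisfies $|\Phi(f)|\le3\|f\|_\infty$. We denote the arguments of $f$ by
$(u,s)$ and put $\omega_k(s)=\la b_1(k-1)\{(1-s^2)/4\}^k$. We claim that, if
$0\le f\le1$,
\begin{equation}\label{eq:bal}
\limsup_{N\to\infty}\big|\mu_N[\Phi(f)1_{\{J=2k\}}]-\mu_N[\Phi(f\omega_k)]\big|
\le C_k\sqrt\e.
\end{equation}

To see this, consider the frames such that $y\in n\Z$, $n/2\le y-x\le4n$, and
there is no long excursion in $[0,x]$. For large $N$ we have $L=x$ on $A(o)$,
while $L=x+2k$ and $J=2k$ on $A_k(o)$. Conversely, every non-zero term of
$\Phi(f\omega_k)$ arises from exactly one such $A(o)$, and every non-zero term
of $\Phi(f)1_{\{J=2k\}}$ from exactly one such $A_k(o)$. Each path lies in at
most four of the sets $A(o)$ and in at most four of the sets $A_k(o)$.

By \eqref{eq:rho} and \eqref{eq:w}, $w_k(o)-\omega_k(h/(y-x))\to0$ uniformly
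over these frames as $N\to\infty$. By uniform continuity, replacing $L=x$ with
$L=x+2k$ changes the factors $\fa$ and $f$ by $o(1)$. Hence the absolute value
in \eqref{eq:bal} is at most
$$
\sum_o\big|\mu_N(A_k(o))-w_k(o)\mu_N(A(o))\big|+o(1)
\le C_k\Big(n\sum_o\cE_{o,k}\Big)^{1/2}+o(1),
$$
where we used the Schwarz inequality and Lemma \ref{lem:balance}. A pair
$(\eta,z)$ leaves at most four choices for $y$, and then at most $k+1$ choices
for $x$. Thus $\sum_o\cE_{o,k}\le C_k\cE(g_N)\le C_k/N$, and \eqref{eq:bal}
follows.

\medskip\noindent{\it Step 3}. By \eqref{eq:catalan},
$$
\sum_{k\ge1}\omega_k(s)=\frac{\la(1-s)}2=1-\frac\la2(s-\a),
$$
and the series converges uniformly on $[0,1]$. Fix a small $\k>0$.

First take $0\le f\le1$ such that $f=1$ for $s\le\a-2\k$ and $f=0$ for
$s\ge\a-\k$. Choose $K$ with $\sum_{k\le K}\omega_k\ge1+\la\k/4$ on the support
of $f$. Summing \eqref{eq:bal} over $k\le K$ gives
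$$
\frac{\la\k}4\limsup_{N\to\infty}\mu_N[\Phi(f)]\le C_K\sqrt\e.
$$
Secondly take $0\le f\le1$ such that $f=1$ if $u\ge\k$ and $s\ge\a+2\k$, and
$f=0$ if $u=0$ or $s\le\a+\k$. Then $\Phi(f)=0$ on $\{J=0\}$, and for every $K$
$$
\frac{\la\k}2\limsup_{N\to\infty}\mu_N[\Phi(f)]
\le3\limsup_{N\to\infty}\mu_N(L<N,\ J>2K)+C_K\sqrt\e.
$$
In view of \eqref{eq:J}, in both cases $\limsup_N\mu_N[\Phi(f)]$ tends to $0$ as
$\e\downarrow0$.

The interval $[L+n,L+2n]$ contains a point of $n\Z$. On $\{L<N\}$, the path is
positive on $(L,L+2n]$ outside an event of probability at most $C\e+o(1)$, by
\eqref{eq:meso}. Extending paths by zero beyond $N$, we conclude that the
probabilities of the events
\begin{align}
&\{L<N,\ \eta_y<(\a-2\k)(y-L)\text{ for all }y\in[L+n,L+2n]\},\label{eq:low}\\
&\{\k N\le L<N,\ \eta_y>(\a+2\k)(y-L)\text{ for all }y\in[L+n,L+2n]\}
\label{eq:high}
\end{align}
tend to $0$ when first $N\to\infty$ and then $\e\downarrow0$.

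\medskip\noindent{\it Step 4}. Along a further subsequence, $(\psi^N_\eta,L/N)$
converges in law to a pair $(\psi,\ell)$, where $\psi$ has the law $Q$. Since
$\eta\le\sqrt N$ on $[0,L]$, we have $\psi=0$ on $[0,\ell]$. The event
$$
\{\ell<1,\ \psi(u)<(\a-2\k)(u-\ell)\text{ for all }u\in[\ell+\e/2,\ell+2\e]\}
$$
is open. By the estimate for \eqref{eq:low}, its probability tends to $0$ with
$\e$. Fatou's lemma, followed by $\k\downarrow0$, shows that
$\limsup_{u\downarrow\ell}\psi(u)/(u-\ell)\ge\a$ almost surely on $\{\ell<1\}$.
In particular $\ell=l(\psi)$ almost surely on $\{\psi\not\equiv0\}$. The second
half of \eqref{eq:slope} follows in the same way from \eqref{eq:high}. The
statement at $r(\psi)$ follows by the symmetry $x\mapsto N-x$. This proves (1).

If $\psi^N_\eta\to0$, the estimate for \eqref{eq:low} gives $\mu_N(L<N)\to0$.
Together with \eqref{eq:meso}, this proves (2).
\end{proof}

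\section{Proof of Theorem \ref{thm:hydro}}

We show that $\{\psi^N\}$ is tight, that its limit points solve the free
boundary problem, and that the solution is unique. The first two subsections
apply to every $\la>0$ and to arbitrary initial distributions.

\subsection{Tightness}

\begin{lem}\label{lem:tight}
The laws of $\psi^N$ on $D([0,\infty),X)$ are tight. Every limit point is
concentrated on continuous functions with property {\rm(b)}.
\end{lem}

\begin{proof}
For a smooth function $G(t,u)$, put
$$
F_t(\eta)=\frac1{N^2}\sum_xG(t,x/N)\eta_x,\qquad V_t=N^2\cL_\si F_t,\qquad
|G_t|_N^2=\frac1N\sum_xG(t,x/N)^2.
$$
The martingale
\begin{equation}\label{eq:mart}
F_t(\eta(t))-F_0(\eta(0))-\int_0^t(\partial_sF_s+V_s)(\eta(s))ds
\end{equation}
has jumps of size $O(N^{-2})$, which occur at rate $O(N^3)$. By Doob's
inequality it tends to $0$ in $L^2$, locally uniformly in time.

If $\pi_\si(g^2)=1$, reversibility and the Schwarz inequality give
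$$
\pi_\si(V_tg^2)\le C\big(N|G_t|_N^2\big)^{1/2}\cE_\si(g)^{1/2}
\le N\cE_\si(g)+C|G_t|_N^2.
$$
So the largest eigenvalue of $N^2\cL_\si+NV_t$ is at most $CN|G_t|_N^2$. By the
Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL}, the expectation of
$\exp\{N\int_s^tV_\tau(\eta(\tau))d\tau\}$ in equilibrium is at most the
exponential of the time integral of this eigenvalue. Using \eqref{eq:pimin}, we
obtain for every initial distribution
\begin{equation}\label{eq:FK}
\mathbb P\Big[\int_s^tV_\tau(\eta(\tau))d\tau>C+C\int_s^t|G_\tau|_N^2d\tau\Big]
\le e^{-N},
\end{equation}
with $C$ independent of $G$, $s$ and $t$.

If $G$ does not depend on time, apply \eqref{eq:FK} to $\pm G/\sqrt{t-s}$ for
all $s<t$ in $N^{-2}\Z\cap[0,T]$. Since $|V|\le C_GN$, with probability tending
to one we have
$$
|F(\eta(t))-F(\eta(s))|\le C_G\sqrt{t-s}+o(1)\quad\text{for all }0\le s<t\le T.
$$
Now $F(\eta)=\int G\psi^N_\eta du+O(1/N)$, and countably many of the functionals
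$\psi\mapsto\int G\psi\,du$ generate the topology of the compact space $X$. This
proves the tightness and the continuity of the limits.

If $G\in C_0^\infty((0,T)\times(0,1))$, then \eqref{eq:mart} and \eqref{eq:FK}
show that a limit point satisfies
$$
-\iint\psi\,\partial_tG\,dudt\le C+C\iint G^2dudt
$$
almost surely. By separability, this holds for all such $G$ simultaneously.
Replacing $G$ by its multiples shows that the left hand side is a bounded
functional of $G$ for the $L^2$-norm, which is (b).
\end{proof}

\subsection{Hopf--Cole transformation}

With a profile $\psi$ we associate
$$
v=\frac{1-e^{-\si\psi}}\si\qquad(v=\psi\text{ if }\si=0).
$$
The equation \eqref{eq:pde} is equivalent to the linear equation
\begin{equation}\label{eq:lin}
\partial_tv=\partial_u^2v+\si(1-\si v).
\end{equation}
The functions $v$ and $\psi$ have the same zeros and the same one-sided
derivatives at these zeros. Note also that $0\le\si(1-\si v)\le\si$.

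\begin{lem}\label{lem:bulk}
Every limit point of $\psi^N$ has property {\rm(a)} almost surely.
\end{lem}

\begin{proof}
Let $\si>0$, $\theta=\si/N$ and $\xi_x=e^{-\theta\eta_x}$. If $\eta_x\ge3$, then
\begin{equation}\label{eq:HC}
\cL_\si\xi_x=\frac{\xi_{x-1}+\xi_{x+1}}{\cosh\theta}-2\xi_x.
\end{equation}
Indeed, both sides vanish if $\eta_{x-1}\ne\eta_{x+1}$. If both neighbors have
height $h\ge2$, the new height is $h\pm1$ with probability
$e^{\pm\theta}/(2\cosh\theta)$, so the new value of $\xi_x$ has mean
$e^{-\theta h}/\cosh\theta$. In terms of $v_x=(1-\xi_x)/\si$, the identity
\eqref{eq:HC} reads
$$
N^2\cL_\si v_x=\frac{N^2}{\cosh\theta}(v_{x-1}-2v_x+v_{x+1})
+(\si+o(1))(1-\si v_x).
$$
The last formula also holds for $\si=0$, with $v_x=\eta_x/N$.

Let $G\in C_0^\infty((0,\infty)\times(0,1))$ and $\de>0$. The martingale
associated with $N^{-1}\sum_xG(t,x/N)v_x$ vanishes in the limit, as
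\eqref{eq:mart} does. On the event that $\psi^N>\de$ on the support of $G$, we
may use the above formula and sum by parts. Hence, almost surely under a limit
point, either $\psi$ vanishes somewhere on the support of $G$, or
$$
\iint\big\{v(\partial_tG+\partial_u^2G)+\si(1-\si v)G\big\}dudt=0.
$$
We apply this to a countable dense family of test functions on each rectangle
with rational corners. It follows that $v$ solves \eqref{eq:lin} on
$\{t>0,\ v>0\}$ in the sense of distributions, and hence is smooth there.
\end{proof}

If (a) and (b) hold, then $v$ has square integrable first derivatives on bounded
time intervals. Consequently $\partial_tv=0$ almost everywhere on $\{v=0\}$, and
\eqref{eq:lin} gives
\begin{equation}\label{eq:energy}
\int_0^T\!\!\int_{\{v(t,\cdot)>0\}}(\partial_u^2v)^2dudt<\infty.
\end{equation}

\subsection{The condition at the free boundary}

\begin{lem}\label{lem:front}
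If $\la>2$, every limit point of $\psi^N$ has property {\rm(c)} almost surely.
\end{lem}

\begin{proof}
Let $f_t$ be the density of the law of $\eta(t)$ with respect to $\pi_\si$. The
relative entropy $\pi_\si(f_t\log f_t)$ lies in $[0,CN]$ by \eqref{eq:pimin}.
Its derivative is at most $-4N^2\cE_\si(\sqrt{f_t})$, because
$(p-q)(\log p-\log q)\ge4(\sqrt p-\sqrt q)^2$. Therefore
\begin{equation}\label{eq:entropy}
\int_0^\infty\cE_\si(\sqrt{f_t})dt\le C/N.
\end{equation}
Let $\mu_N$ be the average of the laws of $\eta(t)$ over $t\in[0,T]$, and write
$\mu_N=\tilde g^2\pi_\si=g^2\pi$ with $\tilde g,g\ge0$. By convexity,
$\cE_\si(\tilde g)\le C/(NT)$. A flip changes $\pi_\si/\pi$ by a factor
$1+O(1/N)$, so
$$
\pi(\eta)\{g(\eta^z)-g(\eta)\}^2
\le2\pi_\si(\eta)\{\tilde g(\eta^z)-\tilde g(\eta)\}^2+CN^{-2}\mu_N(\eta^z).
$$
Summing over $\eta$ and $z$ shows that $N\cE(g)$ is bounded. By Proposition
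\ref{prop:slope} and Fubini's theorem, a limit point almost surely satisfies
\eqref{eq:slope} and its reflection at almost every $t$ with
$\psi(t,\cdot)\not\equiv0$.

Fix such a time, at which the inner integral in \eqref{eq:energy} is also
finite. Suppose that zeros of $v(t,\cdot)$ accumulate at $l$ from the right. By
\eqref{eq:slope}, there are then arbitrarily short components $(p,q)$ of
$\{v(t,\cdot)>0\}$ containing a point $u$ with $v(t,u)\ge\a(u-p)/2$. On such a
component $\partial_uv$ takes the value $0$ and a value at least $\a/2$. Thus
$\int_p^q(\partial_u^2v)^2du\ge\a^2/\{4(q-p)\}$, which is impossible for small
$q-p$. Hence $l$ is the left end of a component. Since $\partial_u^2v$ is square
integrable there, $\partial_uv(t,l+)$ exists, and \eqref{eq:slope} is the
required condition. The argument at $r$ is the same.
\end{proof}

\subsection{Uniqueness of solutions}

We first show that a droplet does not split and that no new droplet appears.

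\begin{lem}\label{lem:interval}
Let $\psi$ be a solution of the free boundary problem. If
$\{\psi(0,\cdot)>0\}$ is an interval, then $\{\psi(t,\cdot)>0\}$ is an interval,
possibly empty, for every $t$. If $\psi(0,\cdot)\equiv0$, then $\psi\equiv0$.
\end{lem}

\begin{proof}
Let $M$ be the set of points $(t,u)$ for which there is a continuous curve
$\gamma:[0,t]\to(0,1)$ with $\gamma(t)=u$ and $v(s,\gamma(s))>0$ for all
$s\le t$. The set $M$ is relatively open. If a rectangle contained in $\{v>0\}$
contains a point of $M$, then all its points with a later time belong to $M$. It
follows that the section $M(t)$ is a union of components of $\{v(t,\cdot)>0\}$.

The section $M(t)$ contains at most one component. Indeed, two of its points are
joined to time $0$ by curves as above, and we may assume
$\gamma_1\le\gamma_2$ by taking their minimum and maximum. On these curves, and
on the initial segment between them, $v$ is bounded below by some $c>0$. Since
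$\partial_tv\ge\partial_u^2v$ wherever $v>0$, the minimum principle excludes a
first time at which $v$ reaches $c/2$ between the curves.

Let $m(t)$ be the maximum of $v(t,\cdot)$ on $[0,1]\setminus M(t)$. It remains
to prove that $m\equiv0$; note that $M$ is empty if $\psi(0,\cdot)\equiv0$. For
$s<t$ and $\e>0$, consider a maximum point $(\tau,u)$ of
$v(\tau,u)-(\si+\e)\tau$ on the compact set $([s,t]\times[0,1])\setminus M$.
Suppose that $\tau>s$ and $v(\tau,u)>0$. Then all nearby points with time at
most $\tau$ lie outside $M$. So $\partial_tv\ge\si+\e$ and $\partial_u^2v\le0$
at $(\tau,u)$, contradicting \eqref{eq:lin}. Therefore $\tau=s$ or
$v(\tau,u)=0$, and letting $\e\downarrow0$ we get
\begin{equation}\label{eq:m}
m(t)\le m(s)+\si(t-s).
\end{equation}

We have $m(0)=0$. Suppose that $m(t_1)>0$, and let
$t_0=\sup\{t<t_1;\ m(t)=0\}$. By \eqref{eq:m}, we have $\si>0$, $t_0<t_1$ and
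$0<m(t)\le\si(t-t_0)$ on $(t_0,t_1]$. For almost every such $t$, property (c)
shows that $\{v(t,\cdot)>0\}$ has a leftmost and a rightmost component. At least
one of them differs from $M(t)$. On that component $v\le m(t)$, and the slope at
its outer end is at least $\a$ in absolute value. The absolute value of the
slope must therefore fall to $\a/2$ within a distance $2m(t)/\a$. By the Schwarz
inequality,
$$
\int_{\{v(t,\cdot)>0\}}(\partial_u^2v)^2du\ge\frac{\a^3}{8m(t)}
\ge\frac{\a^3}{8\si(t-t_0)}.
$$
This contradicts \eqref{eq:energy}.
\end{proof}

\begin{prop}\label{prop:unique}
If $\{\psi_0>0\}$ is an interval, then on each time interval $[0,T]$ there is at
most one solution with initial value $\psi_0$.
\end{prop}

\begin{proof}
Let $v$ and $\tilde v$ be the transforms of two solutions. Suppose that $t_0<T$
is the last time up to which they agree. By Lemma \ref{lem:interval}, applied
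from time $t_0$, we have $v(t_0,\cdot)\not\equiv0$. So there are $u_0$ and
$\de>0$ such that both functions are positive on
$[t_0,t_0+\de]\times[u_0-\de,u_0+\de]$. Choose $K>0$ with
$\a K\tanh(K\de)\ge\si$, and put $\fa(u)=\cosh K(u-u_0)$. Then
\begin{equation}\label{eq:weight}
\a\fa'+\si\fa\le0\ \text{ on }[0,u_0-\de],\qquad
-\a\fa'+\si\fa\le0\ \text{ on }[u_0+\de,1].
\end{equation}

Let $z=v-\tilde v$. For almost every $t\in[t_0,t_0+\de]$,
$$
\frac d{dt}\int_0^1\fa|z|du=\int_{\{z\ne0\}}\fa\,\sgn(z)\,\partial_tz\,du.
$$
By Lemma \ref{lem:interval}, the positivity sets at time $t$ are intervals
$(l,r)$ and $(\tilde l,\tilde r)$. We cut the open set $\{z\ne0\}$ at their
endpoints. On each resulting interval we insert \eqref{eq:lin} and integrate the
term $\fa\,\partial_u^2|z|$ by parts twice, which is allowed by
\eqref{eq:energy}. The integrals obtained add up to
$\int\fa''|z|du=K^2\int\fa|z|du$. An endpoint at which $z=0$ gives a
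non-positive boundary term. Where both functions are positive, the source terms
contribute $-\si^2\fa|z|\le0$.

It remains to examine the intervals on which only one function is positive,
together with their endpoints. Suppose that $l<\tilde l$. Then $\tilde l>0$, so
by (c) the derivative of $|z|$ jumps by $-\a$ at $\tilde l$. The boundary terms
at $\tilde l$ therefore add up to $\a\fa(\tilde l)$. The boundary term at $l$ is
$-\fa(l)\partial_uv(t,l+)\le-\a\fa(l)$. The source term on $(l,\tilde l)$ is at
most $\si\fa$. The total is at most
$$
\int_l^{\tilde l}(\a\fa'+\si\fa)du\le0,
$$
by \eqref{eq:weight}. The case $\tilde l<l$ and the right endpoints are treated
in the same way. Thus $\frac d{dt}\int\fa|z|du\le K^2\int\fa|z|du$. Gronwall's
lemma gives $z=0$ up to time $t_0+\de$, contradicting the choice of $t_0$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:hydro} and Corollary \ref{cor:sub}}

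Every $\psi_0\in X$ is a uniform limit of rescaled paths in $\Om_N$. Lemmas
\ref{lem:tight}, \ref{lem:bulk} and \ref{lem:front} therefore show that a
solution exists, and that every limit point of $\psi^N$ is concentrated on
solutions with initial value $\psi_0$. By Proposition \ref{prop:unique}, the
limit is unique and deterministic. Since it is continuous, \eqref{eq:conv}
follows. This proves Theorem \ref{thm:hydro}.

For the corollary, let $\psi$ be a limit point. It has property (a) by Lemma
\ref{lem:bulk}. If $\si=0$ and $\psi_0\equiv0$, the maximum principle gives
$\psi\equiv0$. Otherwise let $\hat\psi_0$ be equal to $\psi_0$ on one component
of $\{\psi_0>0\}$ and to $0$ elsewhere. Take paths approximating $\hat\psi_0$,
and replace them by their minimum with $\eta(0)$. The monotone coupling then
shows that $\psi\ge\hat\psi$, where $\hat\psi$ is the solution in Theorem
\ref{thm:hydro} with initial value $\hat\psi_0$, no force, and any parameter
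$\hat\la>2$. For smooth $G$ vanishing at $0$ and $1$, integration by parts and
(c) give
$$
\Big|\frac d{dt}\int G\hat\psi\,du-\int G''\hat\psi\,du\Big|
\le2(1-2/\hat\la)\|G\|_\infty
$$
for almost every $t$. Applying this to the sine basis, we see that $\hat\psi$
converges as $\hat\la\downarrow2$ to the solution of the heat equation with zero
boundary values and initial value $\hat\psi_0$. That solution is positive on
$(0,\infty)\times(0,1)$, and hence so is $\psi$. Thus $v$ solves the linear
equation \eqref{eq:lin} on the whole strip, which determines it. This proves
Corollary \ref{cor:sub}.

\section{Proofs of Theorems \ref{thm:cutoff} and \ref{thm:gap}}

In this section $\la>2$ and $\si=0$. We will use the standard bound
\begin{equation}\label{eq:TV}
\|e^{t\cL}(\eta,\cdot)-\pi\|_{TV}\le\frac{e^{-t\gap_N}}{\min\pi}
\le e^{CN-t\gap_N}
\end{equation}
for reversible chains, see \cite{LP}.

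\subsection{A variance estimate}

For even $n$, let $Z_n$ be the total weight of $\Om_n$, with $Z_0=1$. By
\eqref{eq:catalan},
$$
\sum_{k\ge0}Z_{2k}z^k=\Big\{1-\frac\la2\big(1-\sqrt{1-4z}\big)\Big\}^{-1}.
$$
The only singularity in $|z|<1/4$ is a simple pole at $z_0=(1-\a^2)/4$. Hence
there is $Z_*>0$ such that
\begin{equation}\label{eq:Z}
Z_n=Z_*z_0^{-n/2}\{1+O(e^{-cn})\}.
\end{equation}

\begin{lem}\label{lem:var}
Uniformly over functions $g$ with $\pi(g^2)=1$,
$$
\Var_\pi(g)\le Cn_N\cE(g)^{1/2}+4\pi(g^21_{\cB_N})^{1/2}+o(1).
$$
\end{lem}

\begin{proof}
Consider the points $x_i=8n_Ni$ with $i\ge1$ and $x_i\le N-8n_N$. Let $e_i$ be
the excursion containing the step from $x_i$ to $x_i+1$, recorded together with
its position. Let $E_1$ and $E_2$ be the conditional expectations under $\pi$
given the $e_i$ with odd $i$ and with even $i$, respectively. Under either
conditioning, the remaining pieces of the path are independent. Each has the law
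$\pi$ on an interval of length at most $24n_N$. By \eqref{eq:CMT} and the
tensorization of the Poincar\'e inequality,
$$
\|g-E_jg\|\le Cn_N\cE(g)^{1/2},\qquad j=1,2,
$$
where $\|\cdot\|$ is the norm of $L^2(\pi)$.

Let $G_j$ be the event that all the excursions on which $E_j$ conditions have
length at most $2n_N$, and put $g_j=1_{G_j}E_jg=E_j(g1_{G_j})$. Then
$\|g_j\|\le1$ and
$$
\|g-g_j\|\le\de:=Cn_N\cE(g)^{1/2}+\pi(g^21_{\cB_N})^{1/2}.
$$
Prescribe the $e_i$ for $i$ in any set of indices, with lengths
$|e_i|\le2n_N$. All the complementary intervals then have length at least
$4n_N$. By \eqref{eq:Z}, the probability of this prescription is
$$
\{1+O(Ne^{-cn_N})\}\prod_i\la Z_*z_0^{|e_i|/2}.
$$
We use this for the odd indices, the even indices, and all indices. It shows
that $\pi(g_1g_2)=\pi(g_1)\pi(g_2)+o(1)$. Since $|\pi(g^2)-\pi(g_1g_2)|\le2\de$
and $|\pi(g)^2-\pi(g_1)\pi(g_2)|\le2\de$, the lemma follows.
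\end{proof}

\subsection{Proof of Theorem \ref{thm:cutoff}}

\noindent{\it Step 1}. Let $\psi$ be the solution of the free boundary problem
with $\psi_0(u)=\min\{u,1-u\}$, which is the profile of the highest path. We
show that $\psi(t,\cdot)\equiv0$ if and only if $t\ge T_\la$.

Let $H$ solve the heat equation on $(0,1)$ with zero boundary values and initial
value $\psi_0$. Its sine expansion gives $\int_0^1H(t,u)du=a(t)$, and we have
$a'(t)=-2\partial_uH(t,0)$. Since $H$ is concave in $u$, it is non-increasing in
$t$. So $\partial_uH(t,0)$ decreases continuously from $1$ to $0$, and $a$ is
convex. A time $t_1$ at which $\partial_uH(t_1,0)=\a$ therefore attains the
minimum defining $T_\la$.

On $[0,t_1]$ the function $H$ satisfies (a), (b) and (c), so $\psi=H$ there by
Proposition \ref{prop:unique}. At all times $\psi\le H$, by the maximum
principle on $\{\psi>0\}$. Hence, after $t_1$, the slope of $\psi$ at $0$ and at
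$1$ is at most $\a$ in absolute value, and equality always holds in (c). By
Lemma \ref{lem:interval},
$$
\frac d{dt}\int_0^1\psi\,du=\partial_u\psi(t,r-)-\partial_u\psi(t,l+)=-2\a
$$
for almost every $t>t_1$ until $\psi$ vanishes. This happens at time
$t_1+a(t_1)/(2\a)=T_\la$, and $\psi$ remains zero afterwards.

\medskip\noindent{\it Step 2}. Let $t<T_\la$. By Theorem \ref{thm:hydro}, the
process started from the highest path has a height of order $N$ at time $tN^2$,
with probability tending to one. On the other hand $\pi(\cB_N)\to0$, by
\eqref{eq:hardy} with $g=1$. So the total variation distance at time $tN^2$
tends to $1$.

\medskip\noindent{\it Step 3}. Let $t>T_\la$, and take any sequence of initial
paths. By \eqref{eq:entropy}, there are $t_N\in[T_\la,t]$ such that the laws
$\mu_N=g_N^2\pi$ at the times $t_NN^2$, with $g_N\ge0$, satisfy
$\cE(g_N)\le C/N$. By comparison with the highest path, Theorem \ref{thm:hydro}
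and Step 1, we have $\psi^N_\eta\to0$ in probability under $\mu_N$. Proposition
\ref{prop:slope}(2) gives $\mu_N(\cB_N)\to0$, and Lemma \ref{lem:var} gives
$\Var_\pi(g_N)\to0$. Since $g_N\ge0$ and $\pi(g_N^2)=1$, it follows that
$\|g_N-1\|\to0$ in $L^2(\pi)$, and thus $\|\mu_N-\pi\|_{TV}\to0$. The distance
to equilibrium is non-increasing in time, so it also tends to $0$ at time
$tN^2$. As the initial paths were arbitrary, Theorem \ref{thm:cutoff} is proved.

\subsection{Proof of Theorem \ref{thm:gap}}

Let $\pi(g)=0$ and $\pi(g^2)=1$. By \eqref{eq:hardy} with $n_1=N$, we have
$\pi(g^21_{\cB_N})\le CN\cE(g)+o(1)$. Lemma \ref{lem:var} then gives
$1\le C\{N\cE(g)\}^{1/2}+o(1)$. Thus $\gap_N\ge c/N$ for large $N$, and for all
$N$ by irreducibility. Conversely, \eqref{eq:TV} gives
$T_N(1/4)\le CN/\gap_N$, so Theorem \ref{thm:cutoff} implies $\gap_N\le C/N$.

We deduce \eqref{eq:decay} by comparison with a shorter polymer. Let $\eta^\pi$
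and $\eta^-$ be the processes with generator $\cL$ started from $\pi$ and from
the lowest path, under the monotone coupling. Then
\begin{align*}
\Var_\pi(e^{t\cL}F)&\le E\big[\{F(\eta^\pi(t))-F(\eta^-(t))\}^2\big]\\
&\le4\|F\|_\infty^2\sum_x\big\{\pi(\eta_x)-E[\eta^-_x(t)]\big\},
\end{align*}
where the sum is over the $q$ sites on which $F$ depends.

Fix such a site $x$ and an even integer $n\ge4$. Let $x'$ be the even one of $x$
and $x-1$, and put $[y,y']=[x'-n,x'+n]\cap[0,N]$. Denote by $\pi'$ the polymer
measure on $[y,y']$ with zero boundary values. On this interval $\eta^-$
dominates the dynamics associated with $\pi'$, started from its lowest path. By
\eqref{eq:TV} and the lower bound on the gap,
\begin{equation}\label{eq:short}
E[\eta^-_x(t)]\ge\pi'(\eta_x)-ne^{Cn-ct/n}.
\end{equation}
Summing over the possible excursions $e$ on intervals $[i,j]\subset[y,y']$ with
$i<x<j$, we have
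$$
\pi'(\eta_x)=\sum_e\la e_x\frac{Z_{i-y}Z_{y'-j}}{Z_{y'-y}}.
$$
The same formula with $[0,N]$ in place of $[y,y']$ gives $\pi(\eta_x)$. By
\eqref{eq:Z}, the excursions of length $k$ contribute at most
$Ck^2(4z_0)^{k/2}$ to either sum, and $4z_0<1$. For $j-i\le n/2$, the
corresponding terms of the two sums have ratio $1+O(e^{-cn})$, again by
\eqref{eq:Z}. Therefore $\pi(\eta_x)\le C$ and
$|\pi(\eta_x)-\pi'(\eta_x)|\le Ce^{-cn}$.

For large $t$, we take $n$ in \eqref{eq:short} to be a sufficiently small
multiple of $\sqrt t$, rounded to an even integer. This gives
$\pi(\eta_x)-E[\eta^-_x(t)]\le Ce^{-c\sqrt t}$. For bounded $t$ the same
estimate follows from $\pi(\eta_x)\le C$. This proves \eqref{eq:decay} and
completes the proof of Theorem \ref{thm:gap}.

\end{document}
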